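# On the condensation and uniqueness of hypersurfaces of large constant mean curvature in Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider closed embedded hypersurfaces whose constant mean curvature tends to infinity. With no assumption on area, topology, curvature or stability, we prove that the set onto which they condense is in equilibrium as a net of strings under tension, loaded by the gradient of the scalar curvature. We then prove an Alexandrov theorem: in a compact region where the scalar curvature is strictly concave, Ye's spheres are the only closed connected embedded hypersurfaces of large constant mean curvature.

## 1. Introduction

By Alexandrov's theorem, a closed connected embedded hypersurface of constant mean curvature in Euclidean space is a round sphere. A Riemannian manifold is almost Euclidean at small scales, yet it may contain many other hypersurfaces of very large constant mean curvature. They bound thin domains, and one would like to know what these domains can collapse to.

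Throughout, $(M,g)$ is a smooth closed connected manifold of dimension $m=n+1\ge3$ with scalar curvature $R$. The mean curvature is the sum of the principal curvatures.

**Definition 1.1.** A compact set $K\subset M$ is a *condensation set* if it is the Hausdorff limit of closed connected embedded hypersurfaces $\Sigma_i$ of constant mean curvature $H_i\to\infty$. We write $\Omega_i$ for the mean convex domain bounded by $\Sigma_i$ (see Lemma 2.1).

Ye [Ye] showed that a punctured neighborhood of a nondegenerate critical point of $R$ is foliated by spheres of constant mean curvature. We call them *Ye's spheres*. Nondegenerate closed geodesics [MP] and nondegenerate minimal submanifolds of codimension at least two [MMP] are also condensation sets. Mahmoudi, Mazzeo and Pacard asked whether their theorem has a converse. Butscher and Mazzeo [BM], who glued chains of spheres along an axis of symmetry, asked which condensation sets are possible. They asked in particular whether a condensation curve is governed by the geodesic equation or by $\nabla R$. Our main theorem gives the law that every condensation set obeys.

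Recall that a 1-varifold $V$ is a finite measure on the space of tangent lines $(x,\pm e)$, $|e|=1$, and that $\delta V(X)=\int \nabla_eX\cdot e\,dV$.

**Theorem 1.1.** *Let $K$, $\Sigma_i$, $\Omega_i$ be as in Definition 1.1.*

*(a) Along a subsequence, the normalized volume measures of $\Omega_i$ converge to a probability measure $\mu$ on $K$. There are a 1-varifold $V$ supported in $K$ and a constant $\lambda\ge0$, not both zero, such that*
$$\delta V(X)=\lambda\int \nabla R\cdot X\,d\mu \tag{1.1}$$
*for all smooth vector fields $X$. If $H_i^2\big(\frac{n|\Sigma_i|}{H_i|\Omega_i|}-m\big)\to\infty$, then $\lambda=0$, so $V$ is stationary.*

*(b) Suppose that $f$ is smooth near $x\in K$, that $f|_K$ has a local maximum at $x$, and that $\nabla^2f(x)>0$. Then $\nabla f\cdot\nabla R\ge0$ at $x$.*

Part (b) holds at every point of $K$, including those that $V$ and $\mu$ do not see. On curves it gives the equation of a hanging chain.

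**Corollary 1.2.** *Suppose that $K$ is a $C^2$ arc near $x$. If $x$ is an interior point with curvature vector $k\ne0$, then $(\nabla R)^\perp=-\tau k$ at $x$ for some $\tau\ge0$. If $x$ is an endpoint, then $\nabla R(x)$ is a nonnegative multiple of the outward tangent.*

A finer expansion leads to uniqueness.

**Theorem 1.3.** *Suppose that $\nabla^2R<0$ on a compact set $W\subset M$. Then every closed connected embedded hypersurface in $W$ of sufficiently large constant mean curvature is one of Ye's spheres about a local maximum of $R$. In particular, a nondegenerate local maximum of $R$ has a neighborhood in which Ye's spheres are the only closed connected embedded hypersurfaces of constant mean curvature.*

The last statement fails in general at a nondegenerate minimum (Proposition 6.2).

Earlier converse results need a priori control of the hypersurfaces. Mazzeo and Pacard [MP] obtained the minimality of a smooth $K$ under additional geometric hypotheses. When $K$ is a point, $\nabla R=0$ was obtained by Ye [Ye] for regularly centered foliations, and by Laurain [L] for spheres in 3-manifolds under an area bound. The balance between $\nabla R$ and the forces in the necks was found for glued chains of spheres in [BM] and [Bu]. Ye's spheres were known to be unique as a regularly centered foliation [Ye], and to contain the small isoperimetric boundaries when the maxima of $R$ are nondegenerate [N]. Brendle [Br] proved an Alexandrov theorem for a class of warped products in which $R$ is nonincreasing in the radius. Theorem 1.3 needs no symmetry.

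Our starting point is the method by which Qing and Tian [QT] exclude the drifting of spheres in an asymptotically flat end. They take a flux integral that vanishes exactly and evaluate it asymptotically, so that the mass appears. Where uniform roundness is not available, they treat the Gauss map as an almost harmonic map and bound the contribution to the flux by its energy. Here $\nabla R$ takes the place of the mass.

Two new ingredients are needed, because there may be any number of necks, of any shape. First, we use the almost harmonic vector field $y=\epsilon\nabla u$, where $\epsilon=n/H$ and $u$ is the torsion function of $\Omega$. On $\Sigma$ it is parallel to the Gauss map. We expand the flux to all orders with an error *linear* in the energy of $y$ (Proposition 3.1). Second, we prove that the part of the flux carried by the necks is a nonnegative stress (Proposition 4.1).

The use of the torsion function goes back to Reilly [Re] and Weinberger [W]; see [CM] and [MPo] for quantitative versions. The second step is related to the positivity of the flux in [KKS]. It was suggested by continuous Steiner symmetrization [Bk] and by the proof of Alazard and Bresch [AB] that the Hele-Shaw flow decreases area.

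Theorem 1.1 gives necessary conditions, and we do not prove that every such equilibrium is a condensation set. We also point out a discrepancy of sign. In the arXiv version of [BM] the finite chains are centered at a maximum of $R$ along the axis, whereas for embedded hypersurfaces Corollary 1.2 requires the opposite sign. Our sign agrees with [Br], and Proposition 6.2 confirms it by an independent argument.

Section 2 contains the estimates for the torsion function, and Section 3 the expansion of the flux. The positivity of the stress is proved in Section 4. Theorem 1.1 is proved in Section 5 and Theorem 1.3 in Section 6.

## 2. Energy estimates

Let $\Omega\subset M$ be a smooth domain with boundary $\Sigma\neq\emptyset$, outer normal $\nu$ and mean curvature $H$. We call $(\Omega,\epsilon)$ *admissible* if $\epsilon>0$ is small and the function $\eta=\epsilon H-n$ satisfies $|\eta|\le1$. We need $\eta\ne0$ only for comparison spheres. Constants, and the required smallness of $\epsilon$, may depend on $(M,g)$ and on the fixed tensor fields and sets under discussion, but never on $(\Omega,\epsilon)$.

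Put
$$\langle f\rangle_\Omega=\frac1{|\Omega|}\int_\Omega f,\qquad \langle f\rangle_\Sigma=\frac{\epsilon}{|\Omega|}\int_\Sigma f,$$
so that
$$\langle\epsilon\operatorname{div}Z\rangle_\Omega=\langle Z\cdot\nu\rangle_\Sigma. \tag{2.1}$$
For a 2-tensor $S$ define the flux integral
$$\mathcal T(S)=\langle\operatorname{tr}S-S(\nu,\nu)\rangle_\Sigma-n\langle\operatorname{tr}S\rangle_\Omega .$$
It depends only on the symmetric part of $S$. The first variation of area gives, for every vector field $X$ on $\bar\Omega$,
$$\mathcal T(\nabla X)=\epsilon^{-1}\langle\eta\,X\cdot\nu\rangle_\Sigma. \tag{2.2}$$

Let $u$ solve $\epsilon^2\Delta u=m$ in $\Omega$ with $u=0$ on $\Sigma$, and set
$$y=\epsilon\nabla u,\qquad E=\epsilon^2\nabla^2u-g,\qquad P=|y|^2-2u-1.$$
Both $E$ and $P$ vanish on a Euclidean ball of radius $\epsilon$. In general $E$ is symmetric and traceless, and
$$\begin{gathered}\epsilon\nabla y=g+E,\qquad \epsilon\nabla P=2Ey,\qquad \operatorname{div}E=\epsilon\operatorname{Ric}(y),\\ \nabla_iE_{jk}-\nabla_jE_{ik}=\epsilon\operatorname{Rm}(e_i,e_j)y\cdot e_k .\end{gathered}\tag{2.3}$$
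On $\Sigma$ we write $y=w\nu$, where $w>0$, and $t=w-1$. Since $\Delta u=u_{\nu\nu}+Hu_\nu$ there,
$$E(\nu,\nu)=-nt-\eta w,\qquad P=2t+t^2\qquad\text{on }\Sigma. \tag{2.4}$$

**Lemma 2.1.** *If $(\Omega,\epsilon)$ is admissible, then $\Omega$ lies within distance $2n\epsilon$ of $\Sigma$, and $|u|+|y|\le C$. For small $\epsilon$, every closed connected embedded hypersurface of constant mean curvature $n/\epsilon$ bounds an admissible domain with $\eta=0$.*

*Proof.* Let $d$ be the distance to $\Sigma$ in $\Omega$. Along a minimizing normal geodesic, $h=-\Delta d$ satisfies $h'\ge h^2/n-C$ and $h(0)\ge1/\epsilon$. Hence $h'\ge h^2/2n$. It follows that $d\le2n\epsilon$, and that $\Delta d\le-1/\epsilon$ in the barrier sense. The maximum principle [C] gives $-md/\epsilon\le u\le0$. Thus $|u|\le2nm$ and $w\le m$.

Let $Y=\max|y|$. By Bochner's formula $\epsilon^2\Delta|y|^2\ge-C_1\epsilon^2Y^2$, so $|y|^2+C_1\epsilon^2Y^2u$ is subharmonic. Therefore $Y^2\le m^2+C\epsilon^2Y^2$, and $Y\le C$.

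A hypersurface as in the last statement is two-sided. If it did not separate $M$, its lift to the associated infinite cyclic cover would have an unbounded domain on its mean convex side. This contradicts the bound for $d$, whose proof applies in the cover. ∎

For $n=2$, the separation and the bound on the inradius are due to Rosenberg [Ro]. The lemma shows that $\bar\Omega_i\to K$ in Definition 1.1.

The *energy* of $(\Omega,\epsilon)$ is the measure
$$\mathcal D(U)=\langle1_U|E|^2\rangle_\Omega+n\langle1_Ut^2\rangle_\Sigma .$$
The next lemma is a local form of Reilly's identity.

**Lemma 2.2.** *For every smooth function $\varphi$,*
$$\mathcal T(\varphi g)=\int\varphi\,d\mathcal D+\epsilon\langle E(y,\nabla\varphi)+n\,y\cdot\nabla\varphi\rangle_\Omega+\epsilon^2\langle\varphi\operatorname{Ric}(y,y)\rangle_\Omega+\langle\varphi\eta w^2\rangle_\Sigma. \tag{2.5}$$
*Moreover $\langle w\rangle_\Sigma=m$ and $\langle|E|^2\rangle_\Omega\le C$.*

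*Proof.* Applying (2.1) to $\varphi y$ and to $\varphi Ey$ gives
$$\langle\varphi w\rangle_\Sigma=\langle m\varphi+\epsilon\,y\cdot\nabla\varphi\rangle_\Omega, \tag{2.6}$$
$$-\langle\varphi w(nt+\eta w)\rangle_\Sigma=\langle\varphi|E|^2+\epsilon E(y,\nabla\varphi)+\epsilon^2\varphi\operatorname{Ric}(y,y)\rangle_\Omega .$$
By the first identity, $\mathcal T(\varphi g)=-n\langle\varphi t\rangle_\Sigma+n\epsilon\langle y\cdot\nabla\varphi\rangle_\Omega$. Since $wt=t+t^2$, the second then gives (2.5). For the last statement take $\varphi=1$ and use Lemma 2.1. ∎

From now on $\Gamma\subset M$ is a fixed compact set and $U$ is a fixed open neighborhood of it. We measure errors by
$$\mathcal E(U)=\mathcal D(U)+\langle1_U|\eta|\rangle_\Sigma+\exp(-\epsilon^{-1/3}),\qquad \mathcal F(U)=\mathcal E(U)+\epsilon^2\langle1_U\rangle_\Omega .$$

**Lemma 2.3.** *Let $\rho=\exp(-\operatorname{dist}(\cdot,\Gamma)/\sqrt\epsilon)$. For every smooth function $f$ on $\bar\Omega$,*
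$$\langle\rho f^2\rangle_\Omega\le C\langle\rho|\epsilon\nabla f|^2\rangle_\Omega+C\langle\rho wf^2\rangle_\Sigma, \tag{2.7}$$
*with $C$ independent of $f$. Moreover*
$$\langle\rho(|E|^2+P^2)\rangle_\Omega\le C\mathcal E(U),\qquad \langle1_\Gamma\rangle_\Sigma\le C\langle1_U\rangle_\Omega+\mathcal D(U). \tag{2.8}$$

*Proof.* For (2.7), apply (2.1) to $\rho f^2y$, and use $\epsilon\operatorname{div}y=m$ and $\epsilon|\nabla\rho|\le\sqrt\epsilon\rho$. Outside $U$ we have $\rho\le e^{-c/\sqrt\epsilon}$, so Lemma 2.2 gives
$$\langle\rho|E|^2\rangle_\Omega+\langle\rho wt^2\rangle_\Sigma\le C\mathcal E(U).$$
Taking $f=P$ in (2.7) proves the first part of (2.8). The second follows from $1\le2w+t^2$ and (2.6) with a cutoff function $\varphi$. ∎

## 3. Asymptotic analysis

A *moment* is an expression
$$\mathcal M=\langle f_0(y)+f_1(y)P+\Phi(y):E\rangle_\Omega+\langle\psi_0(\nu)+\psi_1(\nu)t\rangle_\Sigma .$$
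Here $f_0,f_1,\psi_0,\psi_1$ and the 2-tensor $\Phi$ are polynomials on the tangent spaces, whose coefficients are fixed smooth tensor fields on $M$. The colon denotes full contraction. The moment is *even* or *odd* if all five polynomials are. We write $\|\mathcal M\|$ for the supremum of the coefficients over $\bar\Omega$, and $B$ for the Euclidean unit ball.

**Proposition 3.1.** *Suppose that the coefficients of $\mathcal M$ are supported in $\Gamma$. Then there are smooth functions $a_0,a_1,\dots$ supported in $\Gamma$ such that, for each $k\ge1$ and all admissible $(\Omega,\epsilon)$,*
$$\Big|\mathcal M-\sum_{j<k}\epsilon^j\langle a_j\rangle_\Omega\Big|\le C(\|\mathcal M\|+\epsilon)\,\mathcal E(U)+C\epsilon^k\langle1_U\rangle_\Omega. \tag{3.1}$$
*We have $a_0=\operatorname{avg}_Bf_0+m\operatorname{avg}_{S^n}\psi_0$. If $\mathcal M$ is even, then $a_j=0$ for odd $j$. If $\mathcal M$ is odd, then $a_j=0$ for even $j$.*

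*Proof.* For moments of a given parity, write $\equiv$ for equality up to
$$\epsilon\mathcal M'+\epsilon^2\mathcal M''+O\big((\|\mathcal M\|+\epsilon)\mathcal E(U)\big),$$
where $\mathcal M'$ and $\mathcal M''$ are moments supported in $\Gamma$, of the opposite and of the same parity respectively. It suffices to prove $\mathcal M\equiv\langle a_0\rangle_\Omega$. Indeed (3.1) then follows by iteration, since by (2.8) every moment supported in $\Gamma$ is $O(\langle1_U\rangle_\Omega+\mathcal E(U))$.

By linearity and a partition of unity, we may assume that $\mathcal M$ has one term, given by a function $a(x)$ times a homogeneous polynomial with constant coefficients in an orthonormal frame. Write $[\,\cdot\,]=\langle a\,\cdot\,\rangle$. Let $\partial$ denote differentiation in the variable $y$, and let $\sigma=\frac12(|y|^2-1)$, so that $u=\sigma-\frac12P$.

Let $Y$, $h$ and $\Psi_{ijk}=-\Psi_{jik}$ be vector, scalar and tensor polynomials with constant coefficients and definite parity. Apply (2.1) to $a$ times each of the fields $Y(y)$, $PY(y)$, $h(y)Ey$ and $u\Psi_{ijk}(y)E_{jk}e_i$. By (2.3) and (2.4),
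$$[\partial\cdot Y+E:\partial Y]_\Omega\equiv[Y\cdot\nu+t\,\partial_\nu Y\cdot\nu]_\Sigma, \tag{3.2}$$
$$[2E(y,Y)+P\,\partial\cdot Y]_\Omega\equiv[2t\,Y\cdot\nu]_\Sigma, \tag{3.3}$$
$$[E(y,\partial h)]_\Omega\equiv-n[th]_\Sigma, \tag{3.4}$$
$$[\partial_i(\sigma\Psi_{ijk})E_{jk}]_\Omega\equiv0. \tag{3.5}$$
The omitted terms are of three kinds. Those quadratic in $E,P,t$, and those containing $\eta$, are errors by Lemma 2.1 and (2.8). The remaining terms in which $a$ or the frame is differentiated form $\epsilon\mathcal M'$. The curvature terms form $\epsilon^2\mathcal M''$. Derivatives of $E$ occur only in the combinations given in (2.3).

*Terms containing $P$ or $t$.* By (3.4) and (3.3) with $Y=\partial h$,
$$[P\,\Delta_yh]_\Omega\equiv2[t(\partial_\nu h+nh)]_\Sigma .$$
The problem $\Delta_yh=f_1$ in $B$, $\partial_\nu h+nh=-\frac12\psi_1$ on $S^n$, has a polynomial solution. This is because $\Delta_y$ is surjective on polynomials, and $\partial_\nu+n$ acts on harmonic homogeneous polynomials of degree $l$ as multiplication by $l+n$. Hence $[f_1P]_\Omega\equiv0$ and $[\psi_1t]_\Sigma\equiv0$. By (3.3), also $[E(y,Y)]_\Omega\equiv0$ for every $Y$.

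*The terms $f_0$ and $\psi_0$.* Taking $\Psi_{ijk}=\delta_{ik}Y'_j-\delta_{jk}Y'_i$ in (3.5) gives $[E:\partial(\sigma Y')]_\Omega\equiv0$. Also $E:\partial(hy)=E(y,\partial h)$. So for fields of the form $Y=hy+\sigma Y'$, identity (3.2) becomes
$$[\partial\cdot Y]_\Omega\equiv[Y\cdot\nu]_\Sigma .$$
Let $h$ be harmonic and homogeneous of degree $l$. The choices $Y=\sigma\,\partial h$ and $Y=|y|^{2j}hy$ give
$$l\,[h]_\Omega\equiv0,\qquad (m+l+2j)\,[|y|^{2j}h]_\Omega\equiv[h]_\Sigma .$$
The functions $|y|^{2j}h$ span all polynomials. Therefore
$$[f_0]_\Omega\equiv(\operatorname{avg}_Bf_0)[1]_\Omega,\qquad [\psi_0]_\Sigma\equiv m(\operatorname{avg}_{S^n}\psi_0)[1]_\Omega .$$
Inserting this in (3.2) and using the divergence theorem on $B$, we obtain $[E:\partial Y]_\Omega\equiv0$ for every $Y$.

*The term $\Phi:E$.* We may take $\Phi$ symmetric and homogeneous of degree $l$, and we argue by induction on $l$. Use the Fischer inner product $\sum\Phi_{jk}(\partial)\Phi'_{jk}$, in which $\partial_i$ is adjoint to multiplication by $y_i$. The orthogonal complement of the symmetric parts of the tensors $\partial Y$ and $y\otimes Y$, which have been treated, is
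$$\mathcal P_l=\{\Phi:\ y_j\Phi_{jk}=0,\ \partial_j\Phi_{jk}=0\}.$$
For $\Phi\in\mathcal P_l$ take $\Psi_{ijk}=\partial_i\Phi_{jk}-\partial_j\Phi_{ik}$. Then
$$\partial_i(\sigma\Psi_{ijk})=(l+1)\Phi_{jk}+\sigma\Delta_y\Phi_{jk}.$$
By (3.5) and the induction hypothesis for $\Delta_y\Phi$,
$$\big[\big((l+1)\Phi+\tfrac12|y|^2\Delta_y\Phi\big):E\big]_\Omega\equiv0 .$$
The operator $l+1+\frac12|y|^2\Delta_y$ maps $\mathcal P_l$ to itself. It is positive definite, since $|y|^2$ is adjoint to $\Delta_y$, so it is onto. Hence $[\Phi:E]_\Omega\equiv0$ for all $\Phi$. ∎

The functions $a_j$ do not depend on $\Omega$, so we may compute them on convenient domains. We use the approximate solutions of [Ye], [PX] and [N], and recall their construction. Put $\gamma=\frac1{2(m+2)}$.

**Lemma 3.2.** *For $q\in M$ and small $\epsilon$ there is a unique small pair $(\xi,b)\in C^{2,\alpha}(S^n)\times T_qM$, with $\xi$ orthogonal to the linear functions, such that*
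$$\Sigma_{q,\epsilon}=\{\exp_q(\epsilon(1+\xi(\omega))\omega):\omega\in S^n\}$$
*satisfies $\epsilon H=n+b\cdot\omega$. We have $\xi=O(\epsilon^2)$ and $b=\epsilon^3\beta(q,\epsilon)$, where $\beta$ is smooth, even in $\epsilon$, and $\beta(q,0)=-\gamma\nabla R(q)$.*

*After the enclosed domain is identified with $B$, the quantities $\epsilon^{-2}E$ and $\epsilon^{-2}t$ are continuous in $(q,\epsilon)$ with values in $C^{0,\alpha}$, up to $\epsilon=0$. We denote their values at $\epsilon=0$ by $E_q$ and $t_q$.*

*Proof.* In normal coordinates at $q$, the rescaled metric $g_{jk}(\epsilon z)=\delta_{jk}+O(\epsilon^2)$ is smooth in $(q,\epsilon,z)$, also for $\epsilon\le0$. At $\epsilon=0$ the linearization of the equation is the isomorphism $(\xi,b)\mapsto-(\Delta_{S^n}+n)\xi-b\cdot\omega$. The implicit function theorem gives existence, uniqueness, smooth dependence and $\xi=O(\epsilon^2)$. The symmetry $(\epsilon,z)\mapsto(-\epsilon,-z)$ shows that $b$ is odd in $\epsilon$.

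The expansion of the volume element in normal coordinates gives
$$\epsilon H=n-(\Delta_{S^n}+n)\xi-\tfrac{\epsilon^2}3\operatorname{Ric}(\omega,\omega)-\tfrac{\epsilon^3}4\nabla_\omega\operatorname{Ric}(\omega,\omega)+O(\epsilon^4).$$
By the contracted Bianchi identity, the projection of $\nabla_\omega\operatorname{Ric}(\omega,\omega)$ onto the linear functions is $\frac2{m+2}\nabla R\cdot\omega$. This determines $\beta(q,0)$.

Finally, pull the rescaled domain back to $B$ by $z\mapsto(1+\xi(z))z$, extending $\xi$ by a bounded linear operator. The Dirichlet problem for $u$ then depends smoothly on $(q,\epsilon)$ and differs from the Euclidean one by $O(\epsilon^2)$. The last statement follows from Schauder theory. ∎

If $p$ is a nondegenerate critical point of $R$, the equation $\beta(q,\epsilon)=0$ has a unique solution $q(\epsilon)$ near $p$. Since $\beta$ is even in $\epsilon$, we have $\operatorname{dist}(q(\epsilon),p)=O(\epsilon^2)$. The hypersurfaces $\Sigma_{q(\epsilon),\epsilon}$ are Ye's spheres.

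For a fixed tensor field $S$, the flux $\mathcal T(S)$ is an even moment with $a_0=0$. Denote its coefficient $a_2$ by $LS$. On $\Sigma_{q,\epsilon}$ we have $\mathcal E(M)=O(\epsilon^3)$, so
$$LS(q)=\lim_{\epsilon\to0}\epsilon^{-2}\,\mathcal T(S)\big|_{\Sigma_{q,\epsilon}} .$$
In particular $L$ is linear and local. By (2.2) and Lemma 3.2,
$$L(\nabla X)=-\gamma\,\nabla R\cdot X. \tag{3.6}$$
We define the *stress* by removing this contribution from the flux:
$$\mathcal S(S)=\mathcal T(S)-\epsilon^2\langle LS\rangle_\Omega .$$

**Corollary 3.3.** *Let $\mathcal N_1$ be an odd moment and $\mathcal N_2$ an even moment, both supported in $\Gamma$. Suppose that $\mathcal T(S)=\epsilon\mathcal N_1+\epsilon^2\mathcal N_2+O(\epsilon^3)$ on $\Sigma_{q,\epsilon}$ for every $q$. Then, for all admissible $(\Omega,\epsilon)$,*
$$\epsilon\mathcal N_1+\epsilon^2\mathcal N_2=\epsilon^2\langle LS\rangle_\Omega+O(\epsilon\mathcal F(U)).$$

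*Proof.* By Proposition 3.1 this holds with some smooth function in place of $LS$. Evaluation on $\Sigma_{q,\epsilon}$ shows that this function is $LS$. ∎

**Corollary 3.4.** *Suppose that $\eta=0$. For fixed $X$, and for fixed $\varphi$ supported in $\Gamma$,*
$$\mathcal S(\nabla X)=\gamma\epsilon^2\langle\nabla R\cdot X\rangle_\Omega,\qquad \mathcal S(\varphi g)=\int\varphi\,d\mathcal D+O(\epsilon\mathcal F(U)). \tag{3.7}$$

*Proof.* The first identity follows from (2.2) and (3.6). The second follows from (2.5) and Corollary 3.3, since $\mathcal D(M)=O(\epsilon^4)$ and $\eta=O(\epsilon^3)$ on $\Sigma_{q,\epsilon}$. ∎

## 4. Positivity of the stress

By (3.7), the trace of the stress is the energy, up to a small error. We now show that the stress is almost nonnegative in each direction separately.

**Proposition 4.1.** *Let $\theta$ be a smooth function supported in $\Gamma$, and let $A\ge0$ be a smooth symmetric 2-tensor on $M$. If $(\Omega,\epsilon)$ is admissible and $\eta=0$, then*
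$$\mathcal S(\theta^2A)\ge-C\epsilon^{1/3}\mathcal F(U).$$

*Proof.* We allow $\eta\ne0$ until the end. For $\epsilon^{1/3}\le\delta\le1$ put $A_\delta=A+\delta g$ and $S=\theta^2A_\delta$. Then $|\nabla S|\le C|\theta|$. Constants are independent of $\delta$.

Let $\tilde u$ be the anisotropic torsion function:
$$\epsilon^2A_\delta:\nabla^2\tilde u=\operatorname{tr}A_\delta\ \text{ in }\Omega,\qquad \tilde u=0\ \text{ on }\Sigma .$$
Define $\tilde y,\tilde E,\tilde w$ from $\tilde u$ as in Section 2. Then $A_\delta:\tilde E=0$. By the maximum principle and Hopf's lemma, $\tilde u<0$ in $\Omega$ and $\tilde w>0$. Hence
$$\Theta=\sqrt{|\tilde y|^2-2\tilde u},\qquad N=\tilde y/\Theta$$
are smooth on $\bar\Omega$. They satisfy $|N|\le1$, $N=\nu$ on $\Sigma$, and $\epsilon\nabla\Theta=\tilde EN$.

*Step 1: comparison with $u$.* Let $v=\tilde u-u$ and $\zeta=\epsilon\nabla v=\tilde y-y$. Then $\epsilon A_\delta:\nabla\zeta=-A_\delta:E$. By (2.7), $\langle\rho v^2\rangle_\Omega\le C\langle\rho|\zeta|^2\rangle_\Omega$. Applying (2.1) to $\rho vA_\delta\zeta$ gives
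$$\delta\langle\rho|\zeta|^2\rangle_\Omega\le C\langle\rho|v|(|E|+\sqrt\epsilon|\zeta|)\rangle_\Omega .$$
Put $\chi=|E|+|P|+|v|+|\zeta|$ and $\chi_1=\min(1,\chi)$. Since $\sqrt\epsilon/\delta$ is small, these inequalities and (2.8) give
$$\langle1_\Gamma\chi^2\rangle_\Omega\le C\delta^{-2}\mathcal E(U). \tag{4.1}$$
From $\Theta^2-1=P-2v+\zeta\cdot(\tilde y+y)$ and $|\tilde y|\le\Theta$ we get $|\Theta-1|\le C\chi$. As $N-y=(1-\Theta)N+\zeta$ is bounded, it follows that
$$|N-y|\le C\chi_1,\qquad \Theta\chi_1^2\le C\chi^2. \tag{4.2}$$

*Step 2: an exact identity.* For a vector $z$ put
$$\Phi_{jk}(z)=(\nabla_iS_{ij})z_k-(\nabla_iS_{jk})z_i,$$
and on $\Sigma$ put $\psi=\Phi_{jk}(\nu)\nu_j\nu_k$. Since $S:\tilde E=0$, identity (2.2) for $X=\epsilon S\tilde y$ reads
$$\mathcal T(S)=\langle\tilde E(S\nu,\nu)-\epsilon\tilde w\psi+\eta\tilde wS(\nu,\nu)\rangle_\Sigma+n\epsilon\langle\operatorname{div}S\cdot\tilde y\rangle_\Omega. \tag{4.3}$$
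Next apply (2.1) to $S\tilde EN$. We commute derivatives as in (2.3), and use $S_{ij}\nabla_k\tilde E_{ij}=-(\nabla_kS_{ij})\tilde E_{ij}$ and
$$\epsilon\nabla_iN_k=\Theta^{-1}\big(\delta_{ik}+\tilde E_{ik}-(\tilde EN)_iN_k\big).$$
The result is
$$\langle\tilde E(S\nu,\nu)\rangle_\Sigma=\langle G+\epsilon\Phi(N):\tilde E+\epsilon^2\mathcal B(\tilde y,N)\rangle_\Omega, \tag{4.4}$$
where $\mathcal B(z,z')=S_{ij}\operatorname{Rm}(e_i,z')z\cdot e_j$ and
$$G=\Theta^{-1}\operatorname{tr}\big(S\tilde E(I-N\otimes N)\tilde E\big).$$

Let $e$ be a unit vector with $N=|N|e$, and let $\pi$ be the projection onto $e^\perp$. Since $|N|\le1$, we have $\Theta G\ge\delta\theta^2|\pi\tilde E|^2$. By symmetry, $|\pi\tilde E|$ controls every component of $\tilde E$ except $\tilde E(e,e)$. The relation $A_\delta:\tilde E=0$ gives $|\tilde E(e,e)|\le C\delta^{-1}|\pi\tilde E|$. Therefore
$$G\ge c\,\delta^3\theta^2|\tilde E|^2/\Theta\ge c\,\epsilon\,\theta^2|\tilde E|^2/\Theta. \tag{4.5}$$

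*Step 3: removing $\tilde u$ from the lower order terms.* Put
$$\mathcal R=\epsilon\big\langle|\theta|\chi_1|\tilde E|+1_\Gamma(\chi^2+\epsilon^2)\big\rangle_\Omega+\epsilon\mathcal D(U).$$
By (4.2), replacing $\Phi(N)$ by $\Phi(y)$ and $\mathcal B(\tilde y,N)$ by $\mathcal B(y,y)$ in (4.4) costs $O(\mathcal R)$. If $Y$ is a vector field supported in $\Gamma$ and bounded in $C^1$, then
$$\epsilon\langle Y\cdot\zeta\rangle_\Omega=-\epsilon^2\langle v\operatorname{div}Y\rangle_\Omega=O(\mathcal R).$$
This applies to $Y=\operatorname{div}S$. It also applies to $Y_k=\partial_j\Phi_{jk}$, because $\Phi$ is linear. Thus (2.1) for the field $\Phi_{jk}(y)\zeta_ke_j$ gives
$$\epsilon\langle\Phi(y):(\tilde E-E)\rangle_\Omega=\epsilon\langle w(\tilde w-w)\psi\rangle_\Sigma+O(\mathcal R).$$
Combining these facts with (4.3) and (4.4), we obtain
$$\mathcal T(S)=\langle G\rangle_\Omega+\epsilon\mathcal N_1+\epsilon^2\mathcal N_2+\langle\epsilon t(\tilde w-w)\psi+\eta\tilde wS(\nu,\nu)\rangle_\Sigma+O(\mathcal R), \tag{4.6}$$
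with the odd and even moments
$$\mathcal N_1=\langle\Phi(y):E+n\operatorname{div}S\cdot y\rangle_\Omega-\langle(1+t)\psi\rangle_\Sigma,\qquad \mathcal N_2=\langle\mathcal B(y,y)\rangle_\Omega .$$

We claim that $\epsilon\langle t(\tilde w-w)\psi\rangle_\Sigma=O(\mathcal R)$. Let $\Lambda=\sqrt{1+|\zeta|^2}-1$, which is comparable to $\min(|\zeta|,|\zeta|^2)$. Since $t$ is bounded,
$$|t(\tilde w-w)\psi|\le C|\theta|(t^2+\Lambda).$$
The field $Z=y+\tilde y/(1+\Theta)$ is bounded, and $|\epsilon\operatorname{div}Z|\le C+C|\tilde E|/(1+\Theta)$. On $\Sigma$ we have $Z\cdot\nu>0$. Moreover $Z\cdot\nu\ge\frac12$ unless $w<\frac12$ and $\tilde w<1$, in which case $\Lambda\le4t^2$. Hence
$$\langle|\theta|\Lambda\rangle_\Sigma\le C\mathcal D(U)+2\langle\epsilon\operatorname{div}(|\theta|\Lambda Z)\rangle_\Omega .$$
Now $\Lambda\le\chi^2$, $\ \Lambda/(1+\Theta)\le C\chi_1$ and $|\epsilon\nabla\Lambda|\le\chi_1(|E|+|\tilde E|)$. So the last integrand is at most $C1_\Gamma\chi^2+C|\theta|\chi_1|\tilde E|$, which proves the claim.

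*Step 4: conclusion.* By (4.2) and (4.5), for any constant $C_1$ we have
$$C_1\epsilon|\theta|\chi_1|\tilde E|\le G+C\epsilon1_\Gamma\chi^2 .$$
Together with (4.1), this turns (4.6) into
$$\big|\mathcal T(S)-\langle G\rangle_\Omega-\epsilon\mathcal N_1-\epsilon^2\mathcal N_2-\langle\eta\tilde wS(\nu,\nu)\rangle_\Sigma\big|\le\langle G\rangle_\Omega+C\epsilon\delta^{-2}\mathcal F(U). \tag{4.7}$$

First fix $\delta$ and consider $\Sigma_{q,\epsilon}$. By Lemma 3.2 and the Schauder estimates for $v$ on the rescaled domain, $\tilde E$, $\Theta-1$ and $\tilde w-1$ are $O(\epsilon^2)$. So $G=O(\epsilon^4)$, and (4.7) verifies the hypothesis of Corollary 3.3. Hence, for all admissible domains,
$$\epsilon\mathcal N_1+\epsilon^2\mathcal N_2-\epsilon^2\langle LS\rangle_\Omega=O(\epsilon\mathcal F(U)).$$
The left side is affine in $\delta$, so the estimate is uniform for $0\le\delta\le1$.

Now let $\eta=0$. Then (4.7) gives
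$$\mathcal S(\theta^2A)+\delta\,\mathcal S(\theta^2g)\ge-C\epsilon\delta^{-2}\mathcal F(U).$$
By (3.7), $\mathcal S(\theta^2g)\le C\mathcal F(U)$. The choice $\delta=\epsilon^{1/3}$ completes the proof. ∎

## 5. Balance of forces

Let $\Sigma_i=\partial\Omega_i$ be as in Definition 1.1, and let $\epsilon=n/H_i$. We drop the index $i$ when no confusion can arise.

*Proof of Theorem 1.1(a).* Let $\kappa_i=\mathcal D(M)+\epsilon^2$. Pass to a subsequence along which $\epsilon^2/\kappa_i\to\lambda_0\in[0,1]$ and the normalized volume measures converge to a measure $\mu$.

Take $\Gamma=U=M$. By Corollary 3.4 and Proposition 4.1, the linear functionals $\mathcal S/\kappa_i$ satisfy
$$\mathcal S(g)/\kappa_i\to1-\lambda_0,\qquad \liminf\mathcal S(A)/\kappa_i\ge0\quad\text{for all smooth }A\ge0 .$$
Taking $A=(\sup|S|)g\pm S$, we get $\limsup|\mathcal S(S)|/\kappa_i\le\sup|S|$ for every smooth symmetric $S$. By a diagonal argument on a countable $C^0$-dense set, a subsequence of $\mathcal S(S)/\kappa_i$ converges for every smooth $S$.

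The limit extends to a positive functional on continuous symmetric tensors. It is therefore a measure with values in the nonnegative symmetric tensors. Diagonalizing its density, we write it as $S\mapsto\int S(e,e)\,dV$ for a 1-varifold $V$ of mass $1-\lambda_0$. Since $L$ is local and $\bar\Omega_i\to K$, both $V$ and $\mu$ are supported in $K$.

The first identity in (3.7) gives (1.1) with $\lambda=\gamma\lambda_0$. Finally, (2.5) with $\varphi=1$ says that
$$\mathcal D(M)=n\Big(\frac{n|\Sigma_i|}{H_i|\Omega_i|}-m\Big)+O(\epsilon^2),$$
which gives the last statement. ∎

*Proof of Theorem 1.1(b).* Suppose that $\nabla f\cdot\nabla R<0$ at $x$. Subtract $f(x)+\operatorname{dist}(x,\cdot)^4$ from $f$, and interpolate with the constant $-1$ away from $x$. We may thus assume that $f$ is smooth on $M$, that $f(x)=0$, and that $f<0$ on $K\setminus\{x\}$.

Put $U_s=\{f>-s\}$. There are constants $c,s_0>0$, a neighborhood $O$ of $K$ and a smooth tensor $A\ge0$ on $M$ such that
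$$\nabla^2f=cg+A,\qquad \nabla f\cdot\nabla R\le-c\qquad\text{on }O\cap U_{s_0}.$$
For large $i$ we have $\bar\Omega_i\subset O$.

For $0<s\le s_0$, let $h_s(\tau)=e^{-1/(\tau+s)}$ for $\tau>-s$, and $h_s(\tau)=0$ otherwise. Both $h_s$ and $h_s'$ are squares of smooth functions. On $O$, the field $X_s=h_s(f)\nabla f$ satisfies
$$\nabla X_s=c\,h_s(f)\,g+h_s(f)A+h_s'(f)\,df\otimes df. \tag{5.1}$$

Let $s<s'<s''\le s_0$. Apply Corollary 3.4 and Proposition 4.1 to the three terms of $\nabla X_{s'}$, with $\Gamma=\{f\ge-s'\}$ and $U=U_{s''}$. We obtain
$$c\int h_{s'}(f)\,d\mathcal D-C\epsilon^{1/3}\mathcal F(U_{s''})\le\mathcal S(\nabla X_{s'})\le-c\gamma\epsilon^2\langle h_{s'}(f)\rangle_\Omega .$$
Since $h_{s'}(f)$ has a positive lower bound on $U_s$, this gives
$$\mathcal F(U_s)\le C\epsilon^{1/3}\mathcal F(U_{s''})+\exp(-\epsilon^{-1/3}). \tag{5.2}$$

To start an iteration we need a local area bound. By (5.1) and $\mathcal T(\nabla X_{s_0})=0$,
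$$nc\,\langle h_{s_0}(f)\rangle_\Sigma\le n\langle\operatorname{div}X_{s_0}\rangle_\Omega\le C .$$
With Lemmas 2.1 and 2.2, this shows that $\mathcal F(U_{s_0/2})\le C$. Applying (5.2) finitely many times between $s_0/4$ and $s_0/2$, we find that
$$\mathcal F(U_{s_0/4})=O(\epsilon^k)\quad\text{for every }k .$$

On the other hand, let $\Gamma\subset U_{s_0/4}$ be a closed ball about $x$. Since $\Sigma_i$ has points converging to $x$, the monotonicity formula gives $|\Sigma_i\cap\Gamma|\ge c'\epsilon^n$. By (2.8) and $|\Omega_i|\le|M|$,
$$\epsilon^{m+2}\le C\epsilon^2\langle1_\Gamma\rangle_\Sigma\le C\mathcal F(U_{s_0/4}).$$
This is a contradiction. ∎

*Proof of Corollary 1.2.* In normal coordinates $z$ at $x$, let $f=e\cdot z+\beta|z|^2$ with $\beta>0$ small.

At an interior point, $f|_K$ has a local maximum at $x$ whenever $e$ is normal to $K$ and $e\cdot k<-2\beta$. So $e\cdot\nabla R\ge0$ for every normal vector $e$ with $e\cdot k<0$. This is the first claim.

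At an endpoint with outward tangent $T$, the same argument applies to every $e$ with $e\cdot T>0$. This is the second claim. ∎

## 6. Uniqueness

Theorem 1.1 uses the flux to order $\epsilon^2$. To distinguish one sphere from a cluster of spheres we need the order $\epsilon^4$. We avoid computing the coefficients by comparing with Ye's spheres.

**Theorem 6.1.** *Suppose that $K=\{p\}$ in Definition 1.1, where $p$ is a nondegenerate local maximum of $R$. Then $\Sigma_i$ is one of Ye's spheres for all large $i$.*

*Proof.* Use normal coordinates $x$ at $p$, and an orthonormal frame $e_j$ that agrees with the coordinate frame at $p$. Put $z=x/\epsilon$ and $Q=-\nabla^2R(p)>0$, and write $\mathcal D=\mathcal D(M)$.

*Step 1: the flux of a dilation.* Let $X=\frac12\nabla|x|^2$ near $p$. By (2.2) and (2.5),
$$0=\mathcal D+\epsilon^2\langle\operatorname{Ric}(y,y)\rangle_\Omega+\mathcal T(\nabla X-g).$$
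Expand the two even moments on the right by Proposition 3.1, with $k=5$. Since $\nabla X-g$ vanishes at $p$, the error is $o(\mathcal D)+o(\epsilon^4)$. By (2.5) on the spheres $\Sigma_{q,\epsilon}$, the leading coefficient of $\langle\operatorname{Ric}(y,y)\rangle_\Omega$ is $Lg$. So the total coefficient of $\epsilon^2$ is
$$L(\nabla X)=-\gamma\nabla R\cdot X=(\gamma+o(1))\,Q(x,x)\quad\text{on }\Omega_i .$$
The coefficient of $\epsilon^4$ is a fixed smooth function, whose average tends to its value at $p$. Since $\mathcal D$ and $Q$ are nonnegative, we conclude that
$$\epsilon^{-4}\mathcal D+\gamma\langle Q(z,z)\rangle_\Omega$$
converges to a finite limit, which is the same for all sequences condensing to $p$. Evaluating it on Ye's spheres gives
$$\epsilon^{-4}\mathcal D+\gamma\langle Q(z,z)\rangle_\Omega\to\mathcal D_0+\gamma\bar Q, \tag{6.1}$$
where
$$\mathcal D_0=\operatorname{avg}_B|E_p|^2+nm\operatorname{avg}_{S^n}t_p^2,\qquad \bar Q=\frac{\operatorname{tr}Q}{m+2}.$$
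In particular $\mathcal D=O(\epsilon^4)$.

*Step 2: Ye's spheres have the least energy.* Let $\Phi$ and $\psi$ be polynomials whose coefficients are constant near $p$, and put
$$\mathcal M=\langle\Phi(y):E\rangle_\Omega+n\langle\psi(\nu)t\rangle_\Sigma .$$
This moment is $O(\epsilon^2)$ on every $\Sigma_{q,\epsilon}$, so $a_0=a_1=0$. Evaluation on $\Sigma_{p,\epsilon}$ gives
$$a_2(p)=\operatorname{avg}_B\Phi:E_p+nm\operatorname{avg}_{S^n}\psi t_p .$$
Since $\mathcal D=O(\epsilon^4)$, Proposition 3.1 shows that $\epsilon^{-2}\mathcal M\to a_2(p)$ along $\Sigma_i$. Now
$$\epsilon^{-4}\mathcal D\ge2\epsilon^{-2}\mathcal M-\langle|\Phi(y)|^2\rangle_\Omega-n\langle\psi(\nu)^2\rangle_\Sigma ,$$
and the right side tends to
$$\mathcal D_0-\operatorname{avg}_B|\Phi-E_p|^2-nm\operatorname{avg}_{S^n}(\psi-t_p)^2 .$$
Polynomials are dense, so $\liminf\epsilon^{-4}\mathcal D\ge\mathcal D_0$. By (6.1),
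$$\limsup\langle Q(z,z)\rangle_\Omega\le\bar Q. \tag{6.2}$$

*Step 3: there is only one ball.* By Proposition 3.1 and the bound on $y$, the distribution of $y$ with respect to $\langle\cdot\rangle_\Omega$ converges to the uniform distribution on $B$. Hence $\langle Q(y,y)\rangle_\Omega\to\bar Q$ and $\langle u\rangle_\Omega\to-\frac1{m+2}$. With $Y=Q_{jk}x^je_k$,
$$\langle Q(z,y)\rangle_\Omega=\langle Y\cdot\nabla u\rangle_\Omega=-\langle u\operatorname{div}Y\rangle_\Omega\to\bar Q .$$
Together with (6.2), this gives $\langle Q(z-y,z-y)\rangle_\Omega\to0$. So the distribution of $z$ also converges to the uniform distribution on $B$.

Let $\hat\Omega_i$ and $\hat\Sigma_i$ be the images of $\Omega_i$ and $\Sigma_i$ in the coordinates $z$. The fraction of the volume of $\hat\Omega_i$ outside any neighborhood of $\bar B$ tends to zero. Thus $\limsup|\hat\Omega_i|\le|B|$.

Since $\langle1\rangle_\Sigma\to m$, we have $|\hat\Sigma_i|=(m+o(1))|\hat\Omega_i|$. The Euclidean isoperimetric inequality then gives $\liminf|\hat\Omega_i|\ge|B|$. So $\hat\Omega_i\to B$ in $L^1$ and $|\hat\Sigma_i|\to|S^n|$. It follows that the area measures of $\hat\Sigma_i$ converge to that of $S^n$.

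The $\hat\Sigma_i$ are connected and have mean curvature $n$ in metrics that converge smoothly to the Euclidean one on compact sets. By the monotonicity formula they converge to $S^n$ in Hausdorff distance. By Allard's theorem [A], hypersurfaces of bounded mean curvature that converge with multiplicity one to a smooth hypersurface converge in $C^{1,\alpha}$. By Schauder estimates the convergence is smooth.

*Step 4: identification.* For small $c\in\mathbb R^m$, write $\Sigma_i$ as a graph about $\exp_p(\epsilon c)$, in the form of Lemma 3.2. Let $\pi_i(c)\cdot\omega$ be the projection of the graph function onto the linear functions. For the unit sphere seen from $c$, the graph function is
$$-c\cdot\omega+\sqrt{1-|c|^2+(c\cdot\omega)^2}-1 ,$$
whose odd part is $-c\cdot\omega$. So $\pi_i(c)\to-c$ uniformly, and by Brouwer's theorem there are $c_i\to0$ with $\pi_i(c_i)=0$.

Put $q_i=\exp_p(\epsilon c_i)$. The uniqueness in Lemma 3.2 gives $\Sigma_i=\Sigma_{q_i,\epsilon}$ and $\beta(q_i,\epsilon)=0$. Hence $q_i=q(\epsilon)$. ∎

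*Proof of Theorem 1.3.* If the first statement fails, a sequence of counterexamples with $H_i\to\infty$ converges to a connected compact set $K\subset W$. Let $p$ be a minimum point of $R|_K$. Theorem 1.1(b) with $f=-R$ gives $\nabla R(p)=0$. So $p$ is a nondegenerate local maximum of $R$ in $M$. As it also minimizes $R|_K$, it is isolated in $K$. Thus $K=\{p\}$, which contradicts Theorem 6.1.

For the second statement, consider a closed hypersurface in a small ball $B_d(p)$. At its farthest point from $p$ it has $|H|\ge n/2d$. So the first statement applies when $d$ is small. ∎

We finish by showing that the sign of $\nabla^2R$ matters. The proof does not use the preceding sections.

**Proposition 6.2.** *Let $g=e^{-2|x|^4}|dx|^2$ near $0\in\mathbb R^m$, so that $R=8n(m+2)|x|^2+O(|x|^4)$. For all small $\epsilon$, the set $\{|x|<3\epsilon\}$ contains an embedded sphere of constant mean curvature $n/\epsilon$ that is not one of Ye's spheres.*

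*Proof.* In the coordinates $z=x/\epsilon$, the Euclidean mean curvature must be
$$H_e=ne^{-\epsilon^4|z|^4}+4n\epsilon^4|z|^2z\cdot\nu=n+\epsilon^4k+O(\epsilon^8),\qquad k=n(4|z|^2z\cdot\nu-|z|^4).$$
A hypersurface of revolution has a profile $(r(s),h(s))$, where $r$ is the distance to the axis and $h$ is the height. It satisfies
$$r'=\cos\alpha,\qquad h'=\sin\alpha,\qquad \alpha'=H_e-(n-1)\frac{\sin\alpha}r .$$
The function $J=r^{n-1}\sin\alpha-r^n$ satisfies $J'=(H_e-n)r^{n-1}r'$.

Start on the axis with $\alpha=0$ at height $\tau-2$, where $|\tau|\le\frac12$. Near the axis the solution is obtained by contraction from $r^{n-1}\sin\alpha=\int_0^rH_e\,r^{n-1}dr$ and $dh/dr=\tan\alpha$. It depends continuously on $(\tau,\epsilon)$.

For $\epsilon=0$ the solution is the unit semicircle centered at height $\tau-1$, with $\alpha=s$. On it, the part of $k$ that is odd in $\cos s$ equals $8n(1-\tau)\cos s$. Hence
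$$\int_0^\pi k\sin^{n-1}s\cos s\,ds\ge3c$$
for a constant $c>0$ independent of $\tau$.

Fix a small $\beta>0$, and then let $\epsilon$ be small. At $s_1=\pi-\beta$ we have
$$J\ge2c\epsilon^4,\qquad r\le2\beta,\qquad |h-\tau|\le\beta,\qquad \tfrac{5\pi}6<\alpha<\pi .$$
Continue the solution while $r>0$, $\frac\pi2<\alpha<\pi$ and $s\le s_1+1$. Then $r$ decreases, so $J$ changes by at most $C\beta^n\epsilon^4$, and $J\ge c\epsilon^4$. This keeps $r$ and $\sin\alpha$ away from zero.

Where $\alpha\ge\frac{5\pi}6$ we have $r'\le-\frac12$. Where $\alpha\le\frac{5\pi}6$ we have $\alpha'\le-\frac1{8\beta}$. So $\alpha$ reaches $\frac\pi2$ transversally within length $C\beta$. The height at that point is continuous in $\tau$ and equals $\tau+O(\beta)$. It therefore vanishes for some $\tau=O(\beta)$.

Reflection in $\{h=0\}$ is an isometry, and it closes this profile up smoothly. The resulting sphere is embedded, because $h'>0$ away from the axis. It has a neck of radius at most $2\beta$ between two nearly round lobes, so it is not one of Ye's spheres. ∎
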